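\documentclass[]{amsart}
\usepackage[]{amsmath, amsthm, amsfonts, amssymb}

\newcommand {\R} {{\mathbb R}}
\newcommand {\C} {{\mathbb C}}
\newcommand {\Z} {{\mathbb Z}}
\newcommand {\g} {{\mathfrak g}}
\newcommand {\kk} {{\mathfrak k}}
\newcommand {\A} {{\mathcal A}}
\newcommand {\HH} {{\mathcal H}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{con}{Construction}

\begin{document}

\title{K\"ahler manifolds quasi-isometric to solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A simply connected unimodular solvable Lie group is shown to be
bi-Lipschitz to a K\"ahler manifold if and only if it has even dimension and
admits a flat left invariant metric. This is deduced from large scale versions
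of the restrictions on polycyclic K\"ahler groups and K\"ahler
solvmanifolds, in which no group acts on the K\"ahler manifold.
\end{abstract}

\maketitle

All Lie groups in this paper are connected and simply connected, and carry
a left invariant Riemannian metric. The bi-Lipschitz class of such a metric
depends only on the group. We ask when this class contains a K\"ahler metric,
and we answer the question for all unimodular solvable groups. These include
the universal covers of all compact solvmanifolds $G/\Gamma$.
The K\"ahler structure is not required to have any symmetries, or to satisfy any
curvature bounds. The groups which can be made isometric to $\C^n$
give obvious examples, and we prove that there are no others
(corollary~\ref{cor:bilip}). In fact a quasi-isometry, in the coarse sense, is enough.
Under a mild local hypothesis, we show that a unimodular solvable group which is
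quasi-isometric to a uniformly simply connected K\"ahler manifold has polynomial growth
(theorem~\ref{thm:1}), and that it admits a flat left invariant metric if the manifold is
uniformly contractible (theorem~\ref{thm:2}).

The search for metric obstructions to the existence of K\"ahler structures goes back
to Gromov \cite{g1, g2}. For solvable groups, the earlier
results that we know of assume that the K\"ahler structure descends to a compact quotient.
Benson and Gordon \cite{bg1} and Hasegawa \cite{h1} showed that K\"ahler nilmanifolds
are tori. Arapura and Nori \cite{an} proved that polycyclic K\"ahler groups are
virtually nilpotent, and Delzant \cite{dz} extended this to solvable groups.
The conjecture of Benson and Gordon \cite{bg2} on K\"ahler solvmanifolds was settled by
combining these two kinds of restriction; see Arapura \cite{a}, Hasegawa \cite{h2}, and Baues and
Cort\'es \cite{bc}. As in those papers, we go first from solvable to nilpotent and then
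from nilpotent to abelian. However, the known proofs of the first step rest on
Hodge theory and the Albanese map of a compact manifold, and here there is no compact manifold.
We use instead an inequality which survives quasi-isometries (lemma~\ref{lemma:key}), and
cycles which violate it (construction~\ref{con:1}).
The use of reduced unitary cohomology in the large scale geometry
of amenable groups is due to Shalom \cite{s}, and our averaging of forms is close to that of
Antonelli and Young \cite{ay}.

We begin with some terminology. Manifolds are connected.
A complete Riemannian manifold $M$ has {\em weakly bounded geometry} if it is bi-Lipschitz
homeomorphic to one with bounded curvature and positive injectivity radius.
It is {\em uniformly simply connected} (respectively {\em uniformly contractible})
if for every $R$ there is an $R'$ such that all the inclusions $B(y,R)\subset B(y,R')$
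are trivial on $\pi_1$ (respectively null homotopic).
We write $\|\alpha\|$ for the $L^2$ norm of a tensor. On a Lie group $G$, we also use the
larger norm given by
$$\|\alpha\|_*^2=\int_G\ \sup_{B(p,1)}|\alpha|^2\,dp.$$
Any other radius gives an equivalent norm. If $G$ is solvable and unimodular, then by
smoothing the characteristic functions of F{\o}lner sets we get real functions
$\theta_j\in C_c^\infty(G)$ with
\begin{equation}\label{eq:folner}
\|\theta_j\|=1,\qquad \sup_j\|\theta_j\|_*<\infty,\qquad \|d\theta_j\|_*\to 0.
\end{equation}

A solvable group is {\em completely solvable} if $\ad X$ has real eigenvalues for every $X$ in
its Lie algebra. Every solvable $G$ has a {\em real shadow} $G_0$. This is a completely
solvable group which is isometric to $G$ for suitable left invariant Riemannian metrics, and it
equals $G$ when $G$ is completely solvable \cite[theorem C]{ck}. If $G$ is
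unimodular then so is $G_0$, because (\ref{eq:folner}) prevents a bounded
vector field from having constant nonzero divergence.

Until theorem~\ref{thm:1}, $G$ will be completely solvable and unimodular, and
$\g$ will be its algebra of left invariant vector fields. We fix a complete
K\"ahler manifold $(M,\omega)$ of complex dimension $n$ which has weakly bounded geometry, is
uniformly simply connected, and is quasi-isometric to $G$. Since $G$ is uniformly
contractible, the quasi-isometry $\phi:M\to G$ can be taken to be Lipschitz
\cite{bw}, \cite[chap.~9]{dk}, and then smooth by approximation. Note that $\phi$ is proper, and that
$\|\phi^*\alpha\|\lesssim\|\alpha\|_*$. The symbol $\lesssim$ hides a constant which
depends only on these data. Put $\Omega=\omega^{n-1}/(n-1)!$, and let the complex structure $J$ act on
real $1$-forms so that $\alpha\wedge J\beta\wedge\Omega=\langle\alpha,\beta\rangle\vol$.
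The integrability of $J$ is used only in the next lemma.

\begin{lemma}\label{lemma:kahler}
Let $w\in C_c^\infty(M)$ be real and $L>0$. There are a smooth $L^2$ function $u$ and a smooth $1$-form $\beta$
such that
$$\|du\|^2+L^{-2}\|w-u\|^2=\|\beta\|^2+L^2\|d\beta\|^2=\int_M dw\wedge\beta\wedge\Omega.$$
\end{lemma}

\begin{proof}
If $u\in C_c^\infty(M)$ then $Jdu$ is coclosed. Since the Hodge Laplacian $\Delta$ commutes with
$J$ and $d$,
$$\|dJdu\|^2=\langle \Delta Jdu,Jdu\rangle=\langle d\Delta u,du\rangle=\|\Delta u\|^2.$$
As $M$ is complete, $\Delta$ is essentially self adjoint on $C_c^\infty(M)$, so $\|dJdu\|=\|\Delta u\|$
on its whole domain. Take $u=(1+L^2\Delta)^{-1}w$ and $\beta=Jdu$. Then $w-u=L^2\Delta u$, and all three expressions
equal $\|du\|^2+L^2\|\Delta u\|^2$.
\end{proof}

We move $u$ and $\beta$ over to $G$ by the argument which gives the quasi-isometry invariance of
$L^2$ cohomology \cite{p}.

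\begin{lemma}\label{lemma:transfer}
Let $w\in C_c^\infty(G)$. Let $u$ be a smooth function and $\beta$ a smooth $1$-form on $M$, with
$u,du,\beta,d\beta$ in $L^2$. Then there are a smooth function $u'$ and a smooth $1$-form $\beta'$ on $G$, and a function
$F\in W^{1,2}_{loc}(M)$, such that
$$\|du'\|\lesssim\|du\|,\qquad \|w-u'\|\lesssim\|\phi^*w-u\|+\|dw\|_*,$$
$$\|\beta'\|_*\lesssim\|\beta\|+\|d\beta\|,\qquad
\|d\beta'\|_*+\|\beta-\phi^*\beta'-dF\|\lesssim\|d\beta\|.$$
\end{lemma}

\begin{proof}
Balls of a given radius in $M$ have volumes bounded above and below. Write $f_y$ for the average of $f$ on $B(y,1)$.
For each $R\ge1$ there are $R'$ and $C$ such that the following hold for all $y\in M$.
\begin{enumerate}
\item[(i)] $\|f-f_y\|_{B(y,R)}\le C\|df\|_{B(y,R')}$ for every function $f$.
\item[(ii)] For every $1$-form $\beta$, there is a function $f$ on $B(y,R)$ such that
$\|\beta-df\|_{B(y,R)}\le C\|d\beta\|_{B(y,R')}$.
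\end{enumerate}
These are statements about $L^2$ forms with $L^2$ differentials, so they are bi-Lipschitz invariant, and we can check them
for a metric of bounded geometry. Choose a compact smooth domain containing $B(y,R+1)$ in which the loops of this ball contract.
On this domain $d$ has closed range. Thus $f$ is within $C\|df\|$ of a constant, and $\beta$ is within $C\|d\beta\|$ of a closed form,
which is exact on $B(y,R+1)$. The constants can be chosen independently of $y$, since
the pointed manifolds $(M,y)$ are precompact in the Lipschitz topology by the Cheeger--Gromov theorem.

Let $\{y_i\}$ be a maximal $1$-separated subset of $M$. Choose a smooth partition of unity $\{p_i\}$ on $G$, with
$dp_i$ uniformly bounded and $p_i$ supported in a ball of fixed radius about $\phi(y_i)$. Call $i$ and $j$ adjacent if
the supports of $p_i$ and $p_j$ meet. Fix $R$ so that $B_i=B(y_i,R)$ contains $\phi^{-1}(\supp p_i)$, and contains $B(y_j,1)$ for
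all $j$ adjacent to $i$. Let $\|\cdot\|_i$ denote the $L^2$ norm on a ball about $y_i$ whose radius is large but independent of $i$.
Then $\sum_i\|\cdot\|_i^2\lesssim\|\cdot\|^2$.

Set $u'=\sum u_{y_i}p_i$. On $\supp p_k$ we have $du'=\sum(u_{y_i}-u_{y_k})dp_i$, so $|du'|\lesssim\|du\|_k$ by (i).
On $\supp p_i$, the difference $w-u_{y_i}$ is bounded by a multiple of $\|\phi^*w-u\|_i$ plus a multiple of the supremum of $|dw|$
on a ball of fixed radius about $\phi(y_i)$. Summing gives the first two estimates.

Using (ii) with a much larger radius, choose functions $f_i$ on large balls about $y_i$, with average zero on $B(y_i,1)$
and with $\|\beta-df_i\|\lesssim\|d\beta\|_i$ on their domains. For adjacent indices put $c_{ij}=(f_i-f_j)_{y_i}$.
By (i),
$$|c_{ij}|\lesssim\|\beta\|_i+\|d\beta\|_i,\qquad \|f_i-f_j-c_{ij}\|_{B_i}\lesssim\|d\beta\|_i.$$
Restricting to $B(y_k,1)$ shows that $|c_{ki}+c_{ij}-c_{kj}|\lesssim\|d\beta\|_k$ when the three indices
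are mutually adjacent. Set
$$\beta'=\sum c_{ij}\,p_i\,dp_j,\qquad F=\sum f_j\,\phi^*p_j.$$
The estimate for $\beta'$ is clear. Since $\sum dp_i=0$, we have
$$d\beta'=\sum (c_{ki}+c_{ij}-c_{kj})\,dp_i\wedge dp_j$$
on $\supp p_k$, and
$$\beta-\phi^*\beta'-dF=\sum(\beta-df_j)\,\phi^*p_j+\sum(f_i-f_j-c_{ij})\,\phi^*(p_i\,dp_j).$$
The last estimate follows.
\end{proof}

By a {\em $k$-chain} we mean a smooth complex $k$-vector field on $G$, that is, a function
$G\to\Lambda^k\g\otimes\C$. Define $\partial$ by
$\int\langle\partial Z,\alpha\rangle=-\int\langle Z,d\alpha\rangle$ for compactly supported forms $\alpha$.
On $1$-chains this is the divergence. A {\em cycle} is a chain with $\partial Z=0$. Writing $\iota$ for contraction
and using unimodularity, we have
\begin{equation}\label{eq:boundary}
\partial(fZ)=f\partial Z+\iota_{df}Z,\qquad \partial X=0,\qquad \partial(X\wedge Y)=[X,Y]
\end{equation}
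for $X,Y\in\g$. In particular, the contraction of a cycle with an exact $1$-form is a cycle.

Let $\A$ be the algebra of smooth functions on $G$ which are bounded together with all their iterated derivatives along $\g$.
The group acts on it by $(\pi(g)f)(p)=f(pg)$. The uniform closure of $\A$ is the algebra of continuous functions on a compact
$G$-space. Since $G$ is amenable, this space carries invariant probability measures. We fix an extreme one, write
$m(f)$ for the integral of $f$, and let $\HH$ be the corresponding $L^2$ space, with norm $\|\cdot\|_m$. Then $\pi$ is a continuous unitary
representation on $\HH$ whose only invariant vectors are the constants. We apply $m$ to chains and forms with coefficients in $\A$
one coefficient at a time. It commutes with $\partial$ and $d$, because $m(Xf)=0$ for $X\in\g$.

Fix a smooth probability density $\rho$ supported near the identity of $G$. Let
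$S\alpha=\int\rho(g)R_g^*\alpha\,dg$, where $R_g$ is right translation. Cartan's formula gives
\begin{equation}\label{eq:homotopy}
S\alpha-\alpha=dh\alpha+hd\alpha,\qquad |h\alpha|(p)\lesssim\sup_{B(p,1)}|\alpha|.
\end{equation}
A bounded smooth $(2n-k)$-form $\eta$ on $M$ defines a $k$-chain $\phi_\sharp\eta$ by
$$\int_G\langle\phi_\sharp\eta,\alpha\rangle=\int_M\phi^*(S\alpha)\wedge\eta.$$
Its coefficients are finite sums of functions $p\mapsto\int_M\rho_1(\phi(y)^{-1}p)\,\eta_1(y)$, with $\rho_1\in C_c^\infty(G)$ and $\eta_1$ a bounded form of
top degree. So they lie in $\A$. By Stokes' theorem, $\partial\phi_\sharp\eta=\pm\phi_\sharp d\eta$ when $d\eta$ is also bounded. Therefore
$$T=\phi_\sharp\Omega\qquad\text{and}\qquad z=m(T)\in\Lambda^2\g$$
are real $2$-cycles. The next lemma says roughly that if $wT$ can be made almost closed by a small correction, then $w$ is
close to a slowly varying function.

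\begin{lemma}\label{lemma:key}
Let $w\in\A$, and let $E$ be a $2$-chain and $V$ a $1$-chain with coefficients in $\A$. Put $B=\partial(wT+E)$. Then for all $L\ge1$,
$$|m(w\,\partial V)|\lesssim\big(\|E\|_m+L\|B\|_m+\|dw\|_\infty\big)\big(\|\partial V\|_m+L^{-1}\|V\|_m\big).$$
\end{lemma}

\begin{proof}
We first show that if $w,E,V$ have compact support, then
\begin{equation}\label{eq:compact}
\Big|\int_G w\,\partial V\Big|\lesssim\big(\|E\|+L\|B\|+\|dw\|_*\big)\big(\|\partial V\|+L^{-1}\|V\|\big).
\end{equation}
We may assume that they are real. Apply lemma~\ref{lemma:kahler} to $\phi^*w$, call the common value $N^2$, and take
$u',\beta',F$ from lemma~\ref{lemma:transfer}. Then $\|\beta'\|_*\lesssim N$ and $\|d\beta'\|_*\lesssim N/L$. Since $\Omega$ is closed,
$\int\phi^*dw\wedge dF\wedge\Omega=0$. Hence
\begin{align*}
N^2&=\int_M\phi^*(dw\wedge\beta')\wedge\Omega+O(\|dw\|_*N/L)\\
&=\int_G\langle T,dw\wedge\beta'\rangle+O(\|dw\|_*N/L),
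\end{align*}
where the second line comes from applying (\ref{eq:homotopy}) to $dw\wedge\beta'$. As $\iota_{dw}T=B-\partial E$, the last integral equals
$\int\langle B,\beta'\rangle+\int\langle E,d\beta'\rangle$. Consequently
$$LN\lesssim\|E\|+L\|B\|+\|dw\|_*.$$
This implies (\ref{eq:compact}), because
$$\Big|\int w\,\partial V\Big|=\Big|\int(w-u')\partial V-\int\langle V,du'\rangle\Big|
\lesssim(LN+\|dw\|_*)\|\partial V\|+N\|V\|.$$

In general, fix $p\in G$, multiply $w,E,V$ by the function $q\mapsto\theta_j(p^{-1}q)$, and apply (\ref{eq:compact}).
Set $P_jf(p)=\int\theta_j(g)^2f(pg)\,dg$. By (\ref{eq:folner}), we get
\begin{multline*}
|P_j(w\,\partial V)|\lesssim\Big(\sqrt{P_j|E|^2}+L\sqrt{P_j|B|^2}+\|dw\|_\infty\Big)\\
\times\Big(\sqrt{P_j|\partial V|^2}+L^{-1}\sqrt{P_j|V|^2}\Big)+o(1)
\end{multline*}
as $j\to\infty$, uniformly in $p$. Now apply $m$, and use the Cauchy--Schwarz inequality and the identity $m(P_jf)=m(f)$.
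\end{proof}

To produce corrections $E$, we use a theorem of Delorme \cite{de}, in the form given by Cornulier and Tessera \cite[theorem 4]{ct}.
It says that if a unitary representation of a completely solvable Lie group has no nonzero invariant vectors,
then every continuous $1$-cocycle is a limit of coboundaries, uniformly on compact sets.

\begin{lemma}\label{lemma:delorme}
Let $U$ be a $1$-cycle with coefficients in $\A$ such that $m(U)\in[\g,\g]$. For every $\epsilon>0$ there is a $2$-chain $D$ with coefficients in $\A$
such that $\|U-\partial D\|_m<\epsilon$.
\end{lemma}

\begin{proof}
Use the invariant bilinear form $(f,f')=m(ff')$ to identify the dual of $\HH\otimes\g$ with $\HH\otimes\g^*$.
Suppose that $\alpha\in\HH\otimes\g^*$ annihilates every $\partial D$. We have to show that $(\alpha,U)=0$.
Taking $D\in\Lambda^2\g$ shows that $m(\alpha)$ vanishes on $[\g,\g]$. So $m(\alpha)$ annihilates $U$ and every $\partial D$. After subtracting it,
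we can assume that $\alpha$ takes values in the orthogonal complement $\HH'$ of the constants.

Consider the $\HH'$-valued $1$-form on $G$ whose value at $g$ is $\pi(g)\alpha$. Pair it with $f\in\A$. The differential of the resulting
scalar form, evaluated at $g$ on $X\wedge Y$, is $-(\alpha,\partial(f'X\wedge Y))=0$, where $f'=\pi(g^{-1})f$.
So the $\HH'$-valued form has a primitive $c:G\to\HH'$ with $c(1)=0$, and this is a cocycle. For $X\in\g$ and $f\in\A$, integration along $\exp sX$ gives
$$(c(\exp sX),Xf)=(\alpha(X),f)-(\pi(\exp sX)\alpha(X),f),$$
and therefore
$$(\alpha(X),f)=(c(\exp X),f)+\int_0^1(c(\exp sX),Xf)\,ds.$$
Thus $(\alpha,U)$ is given by an expression in $c$ which is continuous for uniform convergence on compact sets.
For the coboundary of an element $f\in\A$, this expression equals $(df,U)=-(f,\partial U)=0$. By Delorme's theorem and the density of $\A$ in $\HH$,
the cocycle $c$ is a limit of such coboundaries.
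\end{proof}

When $G$ is not nilpotent, there are bounded cycles which vanish on a half space, and which are asymptotic to
oscillating multiples of invariant cycles on the opposite side. We now write them down.

\begin{con}\label{con:1}
Suppose that $G$ is not nilpotent. Then $\g$ maps onto the nonabelian Lie algebra of dimension two. To see this, pass to a
nonnilpotent quotient of least dimension. It has a one dimensional ideal $I$. The quotient by $I$ is nilpotent, so
some element $X$ acts on $I$ as the identity. The generalized kernel of $\ad X$ is a subalgebra complementary to $I$, and
those of its elements which commute with $I$ form an ideal with the required quotient.

It follows that there is a homomorphism from $G$ onto the group of affine maps $s\mapsto e^ts+x$ of $\R$. We regard $t$ and $x$ as functions
on $G$. Then
\begin{equation}\label{eq:tx}
dt=\tau,\qquad dx=e^t\xi,
\end{equation}
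where $\tau,\xi\in\g^*$. Let $\kk$ be the ideal $\ker\tau\cap\ker\xi$, and choose $X,X'\in\g$ with
$$\tau(X)=\xi(X')=1,\qquad \tau(X')=\xi(X)=0.$$
Let $\g_\lambda$ be the generalized eigenspaces of $\ad X$. Since $\tau\circ\ad X=0$ and $\xi\circ\ad X=\xi$, the form
$\tau$ vanishes on $\g_\lambda$ for $\lambda\ne0$, and $\xi$ vanishes on $\g_\lambda$ for $\lambda\neq1$.
Let $z_0$ be the component of $z$ in the generalized kernel $\sum\g_\lambda\wedge\g_{-\lambda}$ of $\ad X$.
It is a cycle, because $\ad X$ commutes with $\partial$. Put
$$Y=\iota_\tau z_0\in\g_0\cap\kk,\qquad W=\iota_\xi z_0\in\g_{-1}\subset\kk.$$
The difference $\iota_\tau z-Y$ lies in $\sum_{\lambda\ne0}\g_\lambda$, and hence in $[\g,\g]$.

The operator $1+\ad X$ is nilpotent on $\g_{-1}$. Therefore
$$q(t)=-i\int_0^t e^{-s(1+\ad X)}W\,ds$$
is a polynomial with values in $\g_{-1}\otimes\C$, and $q'+q+[X,q]=-iW$. By (\ref{eq:boundary}) and (\ref{eq:tx}), the chain
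$Z_1=e^{ix}(z_0+e^tX\wedge q(t))$ satisfies
$$\partial Z_1=e^{ix}e^t\,(iW+q'+q+[X,q])=0.$$
Choose a smooth function $\chi(t)$ which equals $1$ for $t\le0$ and $0$ for $t\ge1$. Then $\partial(\chi Z_1)=e^{ix}y(t)$, where
$y=\chi'\cdot(Y+e^tq)$ takes values in $\kk\otimes\C$ and is supported in $[0,1]$. For any function $k(t)$ with values in $\kk\otimes\C$,
$$\partial(e^{ix}X'\wedge k)=e^{ix}(\ad X'+ie^t)k.$$
Since $\ad X'$ has real eigenvalues, we can take $k=(\ad X'+ie^t)^{-1}y$. Define
$$Z=\chi Z_1-e^{ix}X'\wedge k,\qquad V_0=e^{-ix}(\chi X-i\chi'e^{-t}X').$$
Then $Z$ is a cycle, and so is $V_0$, since $\partial V_0=e^{-ix}(\chi'-\chi')$. Both vanish for $t\ge1$. Both have coefficients in $\A$, because
the iterated derivatives of $e^{ix}$ along $\g$ are bounded on $\{t\le1\}$ by (\ref{eq:tx}). For $t\le0$ we have
\begin{equation}\label{eq:asymp}
\iota_\tau Z=e^{ix}Y+O(e^{t/2}),\qquad \iota_\tau V_0=e^{-ix}.
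\end{equation}
\end{con}

\begin{thm}\label{thm:1}
Let $M$ be a uniformly simply connected complete K\"ahler manifold of weakly bounded geometry.
If $M$ is quasi-isometric to a unimodular solvable Lie group $G$, then the real shadow $G_0$ is nilpotent, and
$G_0/[G_0,G_0]$ has even dimension.
\end{thm}

\begin{remark}
Unimodularity is needed, since complex hyperbolic space is a completely solvable group. Some hypothesis on the topology of $M$ is also needed,
since every Lie group is quasi-isometric to a graph of bounded degree, and hence to a Riemann surface of bounded geometry.
We cannot replace ``nilpotent'' by ``abelian'', because there are nilpotent K\"ahler groups which are not virtually abelian \cite{c}.
Finally, the theorem fails for almost K\"ahler manifolds, as $Sol\times\R$ has a left invariant symplectic form.
\end{remark}

\begin{proof}[Proof of theorem]
We can assume that $G=G_0$, so that the previous notation applies. Suppose that $G$ is not nilpotent.

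Fix a smooth function $b:\R\to[0,1]$ which equals $0$ on $(-\infty,-3/4]$ and $1$ on $[-1/2,\infty)$.
Let $0<\ell<1/4$. Choose smooth functions $\eta,v:\R\to[0,1]$ such that
\begin{align*}
\eta&=0\ \text{ on }(-\infty,-2\ell^2],& \eta&=1\ \text{ on }[-\ell^2,\infty),\\
v&=0\ \text{ on }(-\infty,-2\ell],& v&=1\ \text{ on }[-\ell,\infty),
\end{align*}
and $|v'|\le2/\ell$. The function $a=b-\eta$ is supported in $[-3/4,-\ell^2]$, and it equals $1$ on the support of $v'$.
Lemma~\ref{lemma:delorme} applies to the cycle $\iota_\tau T-Y$. So we can write
$$\iota_\tau T=Y+\partial D+\Theta,\qquad \|\Theta\|_m\le1/\sup|a'|,$$
where $D$ and $\Theta$ have coefficients in $\A$.

Now let $r$ be large. Below, $a,b,\eta,v$ and their derivatives are evaluated at $t/r$. The constants in $O(\cdot)$ may depend on
$\ell$ and the choices just made, but not on $r$. Set
$$w=a\,e^{ix},\qquad E=\eta Z-r^{-1}a'e^{ix}D,\qquad V=r\,vV_0.$$
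On the supports of $a$ and $\eta'$ we have $t\le-\ell^2r$. So $d(e^{ix})$ and the error term in (\ref{eq:asymp}) are exponentially small in $r$ there.
Hence $dw=O(r^{-1})$, and
\begin{align*}
\partial(wT)&=r^{-1}a'e^{ix}(Y+\partial D+\Theta)+O(r^{-2}),\\
\partial(\eta Z)&=r^{-1}\eta'e^{ix}Y+O(r^{-2}),\\
\partial(r^{-1}a'e^{ix}D)&=r^{-1}a'e^{ix}\partial D+O(r^{-2}),
\end{align*}
uniformly on $G$. With $B=\partial(wT+E)$, we obtain
\begin{equation}\label{eq:B}
rB=e^{ix}(b'Y+a'\Theta)+O(r^{-1}),\qquad \partial V=v'e^{-ix}.
\end{equation}
Thus the large derivative of $a$ near $0$ has been cancelled, apart from its product with $\Theta$.

The function $w$ and the chains $E,V$ are supported in the slab $-3r/4\le t\le1$. For $j\in\Z$, the pair $(t-jr,\,e^{-jr}x)$ also satisfies (\ref{eq:tx}).
So we can use it in place of $(t,x)$, both in construction~\ref{con:1} and above, and the estimates are uniform in $j$. The resulting slabs are
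disjoint. We sum over $j$, and keep the names $w,E,V,B$ for the sums. These have coefficients in $\A$.

If $f$ is continuous and $r$-periodic, then $m(f(t))=r^{-1}\int_0^rf$, by the invariance of $m$. It follows that
$$m(w\,\partial V)=\int_\R a(s)v'(s)\,ds=1,\qquad \|\partial V\|_m\le2\ell^{-1/2}.$$
The chains $\eta Z$ and $vV_0$ are bounded independently of $\ell$ and $r$. They occupy at most the fractions $2\ell^2+1/r$ and $2\ell+1/r$ of a period.
Together with (\ref{eq:B}), this gives
$$\limsup_{r\to\infty}\|E\|_m\le C\ell,\qquad \limsup_{r\to\infty}r\|B\|_m\le C,\qquad
\limsup_{r\to\infty}r^{-1}\|V\|_m\le C\ell^{1/2},$$
where $C$ does not depend on $\ell$. Apply lemma~\ref{lemma:key} with $L=\ell r$, and let $r\to\infty$. We find that
$$1\lesssim(C\ell+C\ell)(2\ell^{-1/2}+C\ell^{-1/2}).$$
This is false for small $\ell$. Therefore $G$ is nilpotent.

For the last assertion, we show that the skew form $\langle z,\alpha\wedge\alpha'\rangle$ on $H^1(\g)=(\g/[\g,\g])^*$ is nondegenerate.
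If not, there is a nonzero $\alpha\in H^1(\g)$ with $\iota_\alpha z\in[\g,\g]$. Given $\epsilon>0$, lemma~\ref{lemma:delorme} provides $D$ with
$\|\iota_\alpha T-\partial D\|_m<\epsilon$. Write $\alpha=df$ with $f:G\to\R$, choose $X\in\g$ with $\alpha(X)=1$, and set
$$w=e^{if/r},\qquad E=-ir^{-1}wD,\qquad V=r\bar wX.$$
Then $rB=iw(\iota_\alpha T-\partial D)+O(r^{-1})$ and $\partial V=-i\bar w$. Taking $L=r\to\infty$ in lemma~\ref{lemma:key} yields
$1\lesssim\epsilon(1+|X|)$, which is false for small $\epsilon$.
\end{proof}

The first corollary contains the theorem of Arapura and Nori for compact K\"ahler manifolds, which is the case where $M$ is the universal cover.

\begin{cor}\label{cor:poly}
A virtually polycyclic group which is quasi-isometric to a uniformly simply connected complete K\"ahler manifold of weakly bounded geometry
is virtually nilpotent.
\end{cor}

\begin{proof}
A subgroup of finite index is a cocompact lattice in a solvable Lie group $G$ \cite[4.28]{r}, and $G$ is necessarily unimodular.
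By the theorem, the lattice is quasi-isometric to a nilpotent Lie group. So it has polynomial growth, and it is virtually nilpotent by \cite{w}.
\end{proof}

For the passage from nilpotent to abelian, we need to know that averaging respects products. The following is
a case of a result of Antonelli and Young \cite{ay}, which rests on a vanishing theorem of Blanc \cite{bl}. We include a proof in our setting.

\begin{lemma}\label{lemma:product}
Let $G$ be nilpotent. If $\alpha$ and $\gamma$ are closed forms of complementary degrees with coefficients in $\A$, then
$m(\alpha\wedge\gamma)=m(\alpha)\wedge m(\gamma)$.
\end{lemma}

\begin{proof}
We work in the complex of forms whose coefficients are smooth vectors of $\HH$. The functional $\alpha\mapsto m(\alpha\wedge\gamma)$ is continuous for
$\|\cdot\|_m$. It vanishes on coboundaries, since $m$ commutes with $d$ and invariant forms of degree $\dim G-1$ are closed.
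So it is enough to show that $\alpha-m(\alpha)$ is a limit of coboundaries.

Choose a complete flag of ideals $I_j\subset\g$ with $[\g,I_j]\subset I_{j-1}$. Let $\HH_j$ be the space of vectors fixed by $\exp I_j$.
Then $\HH$ is the sum of the constants and the subrepresentations $\HH_{j-1}\ominus\HH_j$. Take $X\in I_j\setminus I_{j-1}$.
On $\HH_{j-1}\ominus\HH_j$, the group $\pi(\exp sX)$ commutes with $G$ and has no nonzero fixed vectors. Let $\Pi_\epsilon$ be the projection
to the spectral subspace on which its generator has absolute value in $[\epsilon,1/\epsilon]$. It commutes with $G$, and hence with $d$.
On forms with coefficients in its image, the Lie derivative $L_X=d\iota_X+\iota_Xd$ is the sum of this invertible generator and
the nilpotent action of $X$ on $\Lambda^*\g^*$. These commute, so $L_X$ is invertible, and
$\Pi_\epsilon\alpha=d(L_X^{-1}\iota_X\Pi_\epsilon\alpha)$. Now let $\epsilon\to0$ and sum over $j$.
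\end{proof}

\begin{thm}\label{thm:2}
Let $M$ be a uniformly contractible complete K\"ahler manifold of weakly bounded geometry and complex dimension $n$.
If $M$ is quasi-isometric to a unimodular solvable Lie group $G$, then the real shadow of $G$ is $\R^{2n}$.
\end{thm}

\begin{proof}
By theorem~\ref{thm:1}, we can assume that $G$ is nilpotent. Both spaces are now uniformly contractible. So the usual induction over the skeleta of
uniform triangulations gives a Lipschitz quasi-inverse $\psi:G\to M$ of $\phi$, and Lipschitz homotopies from $\psi\phi$ and $\phi\psi$ to the identity maps
\cite{bw}, \cite[chap.~9]{dk}. We take these to be smooth. In particular $\phi$ is a proper homotopy equivalence. Comparing cohomology with compact
supports shows that $\dim G=2n$.

The form $\sigma=S\psi^*\omega$ is closed and has coefficients in $\A$. By (\ref{eq:homotopy}) and the homotopy formula for $\psi\phi$, the difference
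$\omega-\phi^*\sigma$ is the differential of a bounded form. The same then holds for $\omega^{n-1}-\phi^*\sigma^{n-1}$. Hence the invariant cycles
$(n-1)!\,z$ and $m(\phi_\sharp\phi^*\sigma^{n-1})$ differ by the boundary of an invariant chain, and they take the same value on any closed invariant $2$-form.

Let $\gamma=\alpha\wedge\alpha'$ with $\alpha,\alpha'\in H^1(\g)$. This form is closed and bi-invariant, so for $f\in C_c^\infty(G)$ we have
$$\int_G f\,\langle\phi_\sharp\phi^*\sigma^{n-1},\gamma\rangle=\deg\phi\int_G(Sf)\,\gamma\wedge\sigma^{n-1}.$$
Thus $\langle\phi_\sharp\phi^*\sigma^{n-1},\gamma\rangle$ is an average of right translates of the function $\deg\phi\cdot(\gamma\wedge\sigma^{n-1})/\vol$.
Let $\bar\sigma=m(\sigma)$, which is a closed invariant form. Applying $m$, and using lemma~\ref{lemma:product} to replace the factors $\sigma$ by $\bar\sigma$ one at a time, we get
$$(n-1)!\,\langle z,\alpha\wedge\alpha'\rangle\vol=\deg\phi\cdot\alpha\wedge\alpha'\wedge\bar\sigma^{n-1}.$$
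By the last part of the proof of theorem~\ref{thm:1}, the pairing $\alpha\wedge\alpha'\wedge\bar\sigma^{n-1}$ on $H^1(\g)$ is nondegenerate.

We finish with the argument of Benson and Gordon \cite{bg1}. If $\g$ is not abelian, it has a nonzero central element $X\in[\g,\g]$.
Every $\alpha\in H^1(\g)$ vanishes on $X$, and $\iota_X\bar\sigma$ is closed. Contracting the identity $\alpha\wedge\bar\sigma^n=0$ with $X$ gives
$\alpha\wedge\iota_X\bar\sigma\wedge\bar\sigma^{n-1}=0$ for all $\alpha$. Therefore $\iota_X\bar\sigma=0$. But then $\iota_X$ kills
all the top degree forms $\alpha\wedge\alpha'\wedge\bar\sigma^{n-1}$, so they vanish. This is impossible, since $H^1(\g)\ne0$.
\end{proof}

We can now answer the question that we started with.

\begin{cor}\label{cor:bilip}
A unimodular solvable Lie group is bi-Lipschitz to a K\"ahler manifold if and only if it has even dimension and admits a flat left invariant metric.
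If the group is completely solvable, this happens only for $\R^{2n}$.
\end{cor}

\begin{proof}
A Riemannian manifold which is bi-Lipschitz to a solvable Lie group is complete, uniformly contractible and of weakly bounded geometry. So theorem~\ref{thm:2} applies,
and the group is isometric to $\R^{2n}$ for a suitable left invariant metric. Conversely, a group of dimension $2n$ with a flat left invariant metric is isometric to $\C^n$.
\end{proof}

For example, let $G/\Gamma$ be a compact solvmanifold such that $\Gamma$ is not virtually abelian. By Bieberbach's theorem, $G$ has no flat left invariant metric.
So for no complex structure on $G$, whether or not it is $\Gamma$-invariant, is there a K\"ahler metric uniformly equivalent to a metric lifted from $G/\Gamma$.
In the contractible case, we can also treat arbitrary discrete solvable groups.

\begin{cor}
If a finitely generated virtually solvable group $\Gamma$ is quasi-isometric to a uniformly contractible complete K\"ahler manifold $M$
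of weakly bounded geometry and complex dimension $n$, then $\Gamma$ contains $\Z^{2n}$ with finite index.
\end{cor}

\begin{proof}
The group is of type $F_\infty$, because it is coarsely $k$-connected for every $k$ \cite[chap.~9]{dk}. A solvable group of type $FP_\infty$ is
virtually of type $FP$ by Kropholler's theorem \cite{k}. So we can assume that $\Gamma$ is solvable and of type $FP$.
We have $H^*(\Gamma,\Z\Gamma)\cong H^*_c(M,\Z)$, since both sides compute coarse cohomology \cite[chap.~5]{ro}. Therefore $\Gamma$ is a solvable
Poincar\'e duality group, and such groups are polycyclic \cite{bi}. As in corollary~\ref{cor:poly}, a subgroup of finite index is a cocompact lattice in
a unimodular solvable Lie group. By theorem~\ref{thm:2}, this lattice acts properly and cocompactly by isometries on $\R^{2n}$, and we conclude by Bieberbach's theorem.
\end{proof}

\end{document}
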